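# Resonance asymptotics for an arbitrary spherically symmetric potential with compact support

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $q\neq0$ be a bounded, spherically symmetric potential in $\mathbb R^d$, $d\ge2$, with compact support, and let $a$ be the radius of this support. The potential may be complex-valued, and nothing is assumed about its behavior near $|x|=a$. Let $n_q(R)$ count the resonances of $-\Delta+q$ of modulus between $1$ and $R$; for even $d$ they are counted on any one non-physical sheet. We prove:

**Theorem.** *$n_q(R)=c_d\,a^dR^d+o(R^d)$ as $R\to\infty$, with an explicit constant $c_d>0$.*

The same formula holds for almost every non-symmetric potential on each line through $q$ in the space of potentials supported in $|x|\le a$.

## 1. Introduction

This paper determines the asymptotic number of resonances of every bounded, compactly supported, spherically symmetric potential. The leading term depends only on the radius of the support.

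On the line, the counting function of any bounded, compactly supported potential has a linear asymptotics, determined by the convex hull of the support [Z1]. In dimension $d\ge2$ there is the upper bound $n_q(R)=O(R^d)$, see [Z2], [V]. It is a long-standing conjecture that the exponent $d$ is attained by every real $q\ne0$; see the survey [Z4]. The general lower bounds are far from this. For odd $d$ and smooth real $q\neq0$ one has $\limsup n_q(R)/R>0$ [SB]. For bounded real $q\ne0$ in $\mathbb R^3$ there is at least one resonance [SZ]. A complex potential may have none [C2].

The exponent $d$ has been reached in the following cases.

- For odd $d$, Zworski [Z3] found the asymptotics for real spherically symmetric potentials with $q\in C^2[0,a]$ and $q(a)\neq0$. Stefanov [St] identified the constant and proved the matching upper bound.
- Christiansen [C3] and Dinh and Vu [DV] carried such results over to generic members of holomorphic families which contain one of these discontinuous potentials.
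- The weaker relation $\limsup \ln n_q(R)/\ln R=d$ holds for generic potentials [C1], [CH1], [CH2], and for potentials of one sign when $d$ is even [C4].

The jump at $|x|=a$ is essential in [Z3], because it provides a leading term for each partial wave. Without it, the potential can be flat at $|x|=a$ and change sign there infinitely often, and no leading term is available. To our knowledge the asymptotics was not known for any $C_0^\infty$ potential in dimension $d\geq2$.

We settle the spherically symmetric case completely, in all dimensions. The conjecture for an arbitrary non-symmetric real potential is not settled here.

The key idea comes from Ramm [R], who showed that the fixed-energy phase shifts with $\ell$ in a Müntz set determine a compactly supported potential; see also Loeffel [Lo]. A transformation operator which does not depend on $\ell$ turns the partial wave data into a function of Nevanlinna class in $\ell$, and such a function cannot vanish at many integers. We use the same mechanism to show that it cannot be exponentially small at many integers. Two results are needed.

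*The first* is the existence of the transformation operator [M, §3.1]. It is proved by successive approximations, and the proof does not use the reality of $Q$.

**Theorem 1.1.** *Let $\int_0^\infty(1+x)|Q(x)|dx<\infty$. There is a continuous kernel $K(x,t)$, $0\le x\le t$, independent of $\nu$, such that*
$$
f(x,\nu)=e^{-\nu x}+\int_x^\infty K(x,t)e^{-\nu t}dt \tag{1.1}
$$
*solves $-f''+Qf=-\nu^2f$ for $\operatorname{Re}\nu\ge0$, and $|K(x,t)|\le C\int_{(x+t)/2}^\infty|Q(y)|dy$.*

*The second* is a quantitative form of the uniqueness theorem used in [R]. Put $\Pi_+=\{\nu:\operatorname{Re}\nu>0\}$. Whenever $\ell$ and $\nu$ occur together, they are related by
$$
\nu=\ell+\tfrac{d-2}{2},\qquad \ell=0,1,2,\dots
$$

**Theorem 1.2.** *Let $F$ be holomorphic and bounded in $\Pi_+$, and let $e^{\varepsilon\nu}F(\nu)$ be unbounded in $\Pi_+$ for every $\varepsilon>0$. Then there is a set $\mathcal L$ of non-negative integers, of density one, such that*
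$$
\nu^{-1}\ln|F(\nu)|\to0\qquad\text{as }\ell\to\infty,\ \ell\in\mathcal L. \tag{1.2}
$$

Theorems of this kind go back to V. Bernstein, Levinson, and Ahlfors and Heins; see [B]. We include a proof. Rozenblum [Ro] used a related density argument for Toeplitz operators with radial symbols. The link between the size of the phase shifts and the support of the potential was studied in [Ho], [DN].

We next collect some standard facts, for which see [DZ, Ch. 3], [C1], [CH2]. Let $Q_a$ be the space of complex $L^\infty$ functions which vanish for $|x|>a$. Replacing $q(x)$ by $a^2q(ax)$ multiplies the resonances by $a$, so in the proofs we take $a=1$. All operators below act in $L^2$ of the unit ball, and $\|q\|$ is the $L^\infty$ norm.

The cut-off free resolvent $G(k)=(-\Delta-k^2)^{-1}$, $\operatorname{Im}k>0$, continues analytically to $\mathbb C$ for odd $d$, and to the logarithmic surface for even $d$. It satisfies
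$$
\|G(k)\|\le c_0/|k|,\qquad 0\le\arg k\le\pi,\quad |k|\ge1. \tag{1.3}
$$
Fix $m=1$ if $d$ is odd, and any integer $m\ne0$ if $d$ is even. Then
$$
G(e^{im\pi}k)=G(k)-mX(k),\qquad X(k)(x,y)=\frac{i\,k^{d-2}}{2(2\pi)^{d-1}}\int_{S^{d-1}}e^{ik\omega\cdot(x-y)}d\omega . \tag{1.4}
$$
A resonance $k\neq0$ is a pole of the continued resolvent of $-\Delta+q$. Equivalently, $I+qG(k)$ is not invertible, and the multiplicity of the resonance is the Gohberg–Sigal multiplicity of this operator function.

For $0\le\arg k\le\pi$ and $|k|\ge\max(1,2c_0\|q\|)$ put
$$
T(k)=(I+qG(k))^{-1}q,\qquad s(k)=\det\bigl(I-mT(k)X(k)\bigr). \tag{1.5}
$$
Here $\|T\|\le2\|q\|$, and $I+qG(e^{im\pi}k)=(I+qG(k))(I-mTX)$. Hence $e^{im\pi}k$ is a resonance exactly when $s(k)=0$, and the multiplicities agree.

Let $\mu_\ell$ be the dimension of the space of spherical harmonics $Y_\ell$ of degree $\ell$, so that $\mu_\ell\sim2\nu^{d-2}/(d-2)!$. Put
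$$
\varphi_\nu(r)=\sqrt{\pi r/2}\,J_\nu(kr),\qquad \chi_\nu(r)=\sqrt{\pi r/2}\,H^{(1)}_\nu(kr).
$$
On functions $r^{(1-d)/2}u(r)Y_\ell$ with $u\in L^2(0,1)$, the operators $G$ and $X$ have the kernels
$$
i\varphi_\nu(\min(r,r'))\,\chi_\nu(\max(r,r')),\qquad 2i\varphi_\nu(r)\varphi_\nu(r'). \tag{1.6}
$$
Consequently, for spherically symmetric $q$,
$$
s=\prod_\ell s_\nu^{\mu_\ell},\qquad s_\nu=1-2im\,b_\nu,\qquad b_\nu=\int_0^1\varphi_\nu\,T\varphi_\nu\,dr. \tag{1.7}
$$

Let $\Omega$ be the plane slit along $(-\infty,-1]$ and $[1,\infty)$. Define
$$
\kappa(\zeta)=\ln\left|\frac{\zeta\, e^{w}}{1+w}\right|,\qquad w=\sqrt{1-\zeta^2},\quad \operatorname{Re}w\ge0,\qquad \kappa_+=\max(\kappa,0). \tag{1.8}
$$
The function $\kappa$ is continuous for $\zeta\ne0$ and vanishes on the slits. The large-order asymptotics of $I_\nu(\nu z)$ and $K_\nu(\nu z)$ [O, Ch. 10], taken at $z=-i\zeta$, give
$$
\nu^{-1}\ln|J_\nu(\nu\zeta)|\to\kappa(\zeta),\qquad J_\nu(\nu\zeta)H^{(1)}_\nu(\nu\zeta)=O(1/\nu), \tag{1.9}
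$$
uniformly on compact subsets of $\operatorname{Im}\zeta>0$.

*The plan of the proof* is as follows.

**Step 1.** At zero energy we form the function $F(\nu)$ corresponding to the one in [R], and show that Theorem 1.2 applies to it. This is the only place where we use that the support of $q$ reaches $r=1$.

**Step 2.** For fixed $\nu$ and $k=\nu\zeta$, the number $b_\nu$ is essentially $\varphi_\nu(1)^2g_\nu(\zeta)$. The function $g_\nu$ is holomorphic and bounded on compact subsets of $\Omega$, and $g_\nu(0)\sim F(\nu)$. Since $0$ is an interior point of $\Omega$, the lower bound at this single energy spreads to most complex energies.

**Step 3.** This gives the number of zeros of $s_\nu$ for $\ell\in\mathcal L$. These zeros alone exhaust the general upper bound, so nothing needs to be known about the other $\ell$.

Section 2 contains the statements, and Section 3 the proofs.

## 2. Statement of the basic results

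Let $n_q(R)$ be the number of resonances, counted with multiplicity, such that
$$
1\le|k|\le R,\qquad m\pi<\arg k<(m+1)\pi .
$$
For odd $d$ it differs by $O(1)$ from the number of all resonances with $|k|\le R$. Put
$$
h(\theta)=\frac4{(d-2)!}\int_0^\infty t^{d-1}\kappa_+(e^{i\theta}/t)\,dt,\qquad c_d=\frac d{2\pi}\int_0^\pi h(\theta)\,d\theta. \tag{2.1}
$$
The integrals are finite by (3.7) below, and $c_d>0$ because $\kappa\to+\infty$ along non-real rays. For odd $d$, this is the constant of [Z3], [St].

**Theorem 2.1.** *Let $d\ge2$. Let $q\neq0$ be bounded, compactly supported and spherically symmetric, and let $a$ be the least number such that $q\in Q_a$. Then*
$$
n_q(R)=c_d\,a^dR^d+o(R^d),\qquad R\to\infty. \tag{2.2}
$$

Thus the conjectured growth holds for all spherically symmetric potentials, including all smooth ones. The resonances of such a potential determine the radius of its support. In even dimensions, all non-physical sheets carry asymptotically the same number of resonances. Finally, no nonzero complex potential without resonances can be spherically symmetric.

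**Theorem 2.2.** *Let $q$ and $a$ be as in Theorem 2.1, and let $p\in Q_a$ be arbitrary. Then (2.2) holds for $q+zp$ for all $z\in\mathbb C$ outside a set of Hausdorff dimension zero. In particular, it holds for almost every real $z$.*

Take $q$ real and smooth, $p=q_1-q$, and $z$ real and close to $1$. It follows that every real $C^\infty$ potential $q_1\in Q_a$ is a $C^\infty$ limit of real potentials in $Q_a$ which satisfy (2.2).

## 3. Proofs

### 3.1. Proof of Theorem 1.2

We may assume $|F|\le1$. Let $w_n$ be the zeros of $F$ in $\Pi_+$. The canonical factorization of a bounded holomorphic function reads
$$
-\ln|F(w)|=\tau\operatorname{Re}w+\sum_n\ln\left|\frac{w+\bar w_n}{w-w_n}\right|+\int_{\mathbb R}\frac{\operatorname{Re}w}{|w-it|^2}\,d\sigma(t),
$$
where $\tau\ge0$, $\sigma$ is a non-negative measure, and
$$
\sum_n\frac{\operatorname{Re}w_n}{1+|w_n|^2}+\int\frac{d\sigma(t)}{1+t^2}<\infty .
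$$
Since $|F(w)|\le e^{-\tau\operatorname{Re}w}$, the hypothesis forces $\tau=0$.

Let $D$ be the disc $|w-1|\le0.1$, and let $dA$ denote area. For $\xi\in\Pi_+$,
$$
\int_D\ln\left|\frac{w+\bar\xi}{w-\xi}\right|dA(w)\le\frac{C\operatorname{Re}\xi}{1+|\xi|^2}.
$$
Indeed, for $|\xi-1|\le0.2$ the integral is bounded. For the other $\xi$, the integrand is at most $2\operatorname{Re}w\operatorname{Re}\xi/|w-\xi|^2$. Taking $\xi=w_n/R$ and using dominated convergence, we get
$$
\frac1R\int_D\ln\frac1{|F(Rw)|}\,dA\le C\sum_n\frac{\operatorname{Re}w_n}{R^2+|w_n|^2}+C\int\frac{d\sigma(t)}{R^2+t^2}\to0,\qquad R\to\infty. \tag{3.1}
$$

Fix $\varepsilon>0$ and let $E_\varepsilon=\{\ell\geq1:|F(\nu)|\le e^{-\varepsilon\nu}\}$. We claim that the number of $\ell\in E_\varepsilon$ with $R\le\nu\le1.1R$ is $o(R)$.

Suppose not. Then there is $\gamma\in(0,1)$ such that, for arbitrarily large $R$, this interval contains $n+1$ such points $\nu_0<\dots<\nu_n$, where $n=\lfloor\gamma R\rfloor$. Decreasing $\gamma$, we may assume $\gamma\ln(e/\gamma)<\varepsilon/2$.

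Let $\Lambda$ be the Lagrange polynomial which interpolates $F$ at these points. The points differ by integers, so $\prod_{j\ne i}|\nu_i-\nu_j|\ge i!\,(n-i)!$. For $w\in RD$ we have $|w-\nu_j|\le0.2R$. Therefore
$$
|\Lambda(w)|\le e^{-\varepsilon R}\frac{(0.4R)^n}{n!}\le e^{-\varepsilon R}\Bigl(\frac{eR}n\Bigr)^n\le e^{-\varepsilon R/2}.
$$
Hermite's formula for the remainder gives
$$
|F(w)-\Lambda(w)|=\left|\frac1{2\pi i}\oint_{|\xi-R|=0.9R}\frac{F(\xi)}{\xi-w}\prod_{j=0}^n\frac{w-\nu_j}{\xi-\nu_j}\,d\xi\right|\le4^{-n}.
$$
Hence $|F|\le e^{-\delta R}$ on $RD$, for some fixed $\delta>0$ and arbitrarily large $R$. This contradicts (3.1) and proves the claim.

Summing over a geometric sequence of $R$ shows that each $E_\varepsilon$ has density zero. The sets $E_{1/j}$ increase with $j$. Choose $N_1<N_2<\dots$ so that $\#(E_{1/j}\cap[0,N])\le N/j$ for $N\ge N_j$. Then $\bigcup_j\bigl(E_{1/j}\cap[N_j,N_{j+1})\bigr)$ has density zero, and (1.2) holds on its complement. $\square$

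### 3.2. The function $F(\nu)$

In Sections 3.2, 3.4 and 3.5, the potential $q=q(r)$ is as in Theorem 2.1, with $a=1$. Put
$$
r=e^{-x},\qquad Q(x)=e^{-2x}q(e^{-x}).
$$
The substitution $u(r)=r^{1/2}f(x)$ turns the zero-energy equation
$$
-u''+(\nu^2-\tfrac14)r^{-2}u+qu=0
$$
into $-f''+Qf=-\nu^2f$. Let $f(x,\nu)$ be the solution (1.1). Here $|K(x,t)|\le Ce^{-x-t}$, so $f(0,\nu)\to1$ as $\nu\to+\infty$. Define
$$
F(\nu)=\int_0^\infty Q(x)e^{-\nu x}f(x,\nu)\,dx. \tag{3.2}
$$

**Lemma 3.1.** *The function (3.2) satisfies the assumptions of Theorem 1.2.*

*Proof.* Insert (1.1) into (3.2) and change variables in the double integral. This yields
$$
F(\nu)=\int_0^\infty e^{-2\nu x}P(x)\,dx,\qquad P(x)=Q(x)+2\int_0^xK(y,2x-y)Q(y)\,dy. \tag{3.3}
$$
Since $|P(x)|\le Ce^{-2x}$, the function $F$ is holomorphic and bounded in $\Pi_+$, with boundary values in $L^2$.

Suppose $e^{\varepsilon\nu}F$ is bounded. Then it belongs to the Hardy space $H^2(\Pi_+)$, and the Paley–Wiener theorem gives $P=0$ on $(0,\varepsilon/2)$. On this interval (3.3) is a homogeneous Volterra equation for $Q$ with a bounded kernel, so $Q=0$ there. This means that $q(r)=0$ for $r>e^{-\varepsilon/2}$, which contradicts the minimality of $a=1$. $\square$

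From now on, $\mathcal L$ is the set which Theorem 1.2 associates with this $F$.

### 3.3. Counting formulas and the upper bound

In this section $q\in Q_1$ is arbitrary. The two lemmas follow the approach of [C1], [St], [C3]. We prove them because we need uniformity in $\ell$ and in $q$, for both parities of $d$.

**Lemma 3.2.** *There is a function $\eta(R)\to0$, depending only on $d$ and $m$, such that*
$$
\ln|s(Re^{i\theta})|\le R^d\bigl(h(\theta)+\eta(R)\bigr) \tag{3.4}
$$
*whenever $R\geq 2$, $0\le\theta\le\pi$ and $\|q\|\le R/(2c_0)$.*

*Proof.* We first check Kapteyn's inequality for all real $\nu>0$:
$$
|J_\nu(\nu\zeta)|\le e^{\nu\kappa(\zeta)}. \tag{3.5}
$$
With $w$ as in (1.8), the function $\zeta^{-\nu}J_\nu(\nu\zeta)(1+w)^\nu e^{-\nu w}$ is holomorphic in $\Omega$. It is bounded, because $\operatorname{Re}w\ge|\operatorname{Im}\zeta|$. On the slits its modulus is $|J_\nu(\nu|\zeta|)|\le1$. The Phragmén–Lindelöf principle gives (3.5).

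Differentiation shows that
$$
t\,\frac{d}{dt}\kappa(t\zeta)=\operatorname{Re}\sqrt{1-t^2\zeta^2}\ge0, \tag{3.6}
$$
with strict inequality for non-real $\zeta$. Moreover $|w|\le1+|\zeta|$ and $|1+w|\ge\max(1,|\zeta|)$. Hence, with $L=e^3$,
$$
\kappa(\zeta)\le1+|\zeta|\ \text{ for all }\zeta\neq0,\qquad \kappa(\zeta)\le-1\ \text{ for }0<|\zeta|\le1/L. \tag{3.7}
$$

By (1.6), the singular values of $X(k)$ are the numbers $2\|\varphi_\nu\|^2_{L^2(0,1)}$, with multiplicities $\mu_\ell$. By (3.5) and (3.6),
$$
2\|\varphi_\nu\|^2_{L^2(0,1)}\le\tfrac\pi2\,e^{2\nu\kappa(k/\nu)},\qquad \nu>0. \tag{3.8}
$$
For $|k|=R$ we have $\|T\|\le R/c_0$. Weyl's inequality therefore gives
$$
\ln|s(k)|\le\sum_\ell\mu_\ell\ln\bigl(1+CR\|\varphi_\nu\|^2_{L^2(0,1)}\bigr).
$$
The terms with $\nu>LR$ contribute $O(1)$, by (3.7) and (3.8). The term $\nu=0$, which occurs only for $d=2$, contributes $O(R)$. Thus
$$
\ln|s(Re^{i\theta})|\le\sum_{0<\nu\le LR}2\nu\mu_\ell\,\kappa_+(Re^{i\theta}/\nu)+O(R^{d-1}\ln R).
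$$
The function $t\kappa_+(e^{i\theta}/t)$ is bounded and continuous on $(0,L]\times[0,\pi]$ and vanishes for $t\ge L$. After division by $R^d$, the sum is asymptotically a Riemann sum, and it tends to $h(\theta)$ uniformly in $\theta$. $\square$

Fix $R_0>\max(1,8|m|c_0\|q\|)$ such that $s$ has no zeros on the semicircle $|k|=R_0$. Let $n(t)$ be the number of zeros of $s$ with $R_0<|k|\le t$ and $\operatorname{Im}k>0$. Then $n_q(t)-n(t)$ is constant for $t\ge R_0$. Put
$$
N(R)=\int_{R_0}^R\frac{n(t)}t\,dt,\qquad M(R)=\frac1{2\pi}\int_0^\pi\ln|s(Re^{i\theta})|\,d\theta .
$$
For spherically symmetric $q$, define $n_\nu$, $N_\nu$ and $M_\nu$ in the same way from $s_\nu$.

**Lemma 3.3.** *For each fixed $q\in Q_1$,*
$$
N(R)=M(R)+O(R^{d-1}). \tag{3.9}
$$
*If $q$ is spherically symmetric, then for all sufficiently large $\nu$ and all $R\ge R_0$,*
$$
|N_\nu(R)-M_\nu(R)|\le C, \tag{3.10}
$$
*with $C$ independent of $\nu$ and $R$.*

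*Proof.* Let $k$ be real, $|k|\ge R_0$. Formulas (1.3) and (1.4), the latter with $m=1$, give $\|X(k)\|\le2c_0/|k|$. Hence
$$
\|mT(k)X(k)\|\le\frac{R_0}{2|k|}\le\frac12. \tag{3.11}
$$
Also $X(k)$ is a scalar multiple of a positive operator, so its trace norm is $C|k|^{d-2}$. Therefore $\operatorname{tr}\ln(I-mTX)$ is a continuous branch of $\ln s$ on each of the two real half-lines, and it is $O(|k|^{d-2})$.

Apply the argument principle to the half-annulus $R_0<|k|<t$. On the outer arc, $\partial_\theta\arg s=t\,\partial_t\ln|s|$. For $t$ outside a discrete set this gives
$$
n(t)=tM'(t)+\frac{\arg s(t)-\arg s(-t)}{2\pi}+\text{const}. \tag{3.12}
$$
Since $M$ is continuous, we may divide by $t$ and integrate. This proves (3.9).

The same identity holds for $s_\nu$. By (3.7) and (3.8), $|s_\nu-1|\le\frac12$ on the inner arc when $\nu$ is large. With principal values of the argument, the constant in (3.12) is then zero, and $M_\nu(R_0)=O(1)$. By (3.11), $|\arg s_\nu(\pm t)|\le R_0/t$. Integration gives (3.10). $\square$

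Since $n$ is non-decreasing, for $\lambda>1$ and large $R$ we have
$$
N(R)-N(R/\lambda)\le n(R)\ln\lambda\le N(\lambda R)-N(R).
$$
Letting $R\to\infty$ and then $\lambda\to1$, we see that (2.2) with $a=1$ follows from
$$
R^{-d}N(R)\to c_d/d. \tag{3.13}
$$
Lemmas 3.2 and 3.3 already give $\limsup R^{-d}N(R)\le c_d/d$.

### 3.4. From zero energy to complex energies

Let $\nu\ge1$, and let $A_\nu$ be the operator $-\partial_r^2+(\nu^2-\frac14)r^{-2}$ in $L^2(0,1)$ with the Dirichlet condition at $r=1$. It is in the limit point case at $r=0$. By Hardy's inequality, $A_\nu\ge\nu^2$.

Let $k=\nu\zeta$, with $\zeta$ in a compact subset of $\Omega$. The distance from $k^2$ to the spectrum of $A_\nu$ is then at least $c\nu^2$. So, for large $\nu$, both $A_\nu-k^2$ and $A_\nu+q-k^2$ have inverses of norm $O(\nu^{-2})$. Define
$$
u_0=r^{\nu+1/2}+k^2(A_\nu-k^2)^{-1}r^{\nu+1/2},\qquad u=u_0-(A_\nu+q-k^2)^{-1}(qu_0).
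$$
These are the unique $L^2$ solutions, equal to $1$ at $r=1$, of the radial equations at energy $k^2$ with the potentials $0$ and $q$. Their $L^2$ norms are $O(\nu^{-1/2})$. Put
$$
g_\nu(\zeta)=\int_0^1q\,u_0\,u\,dr. \tag{3.14}
$$
On any given relatively compact open subset of $\Omega$, this function is holomorphic for large $\nu$, and $g_\nu=O(1/\nu)$ there.

**Lemma 3.4.** *As $\ell\to\infty$ in $\mathcal L$, one has $\nu^{-1}\ln|g_\nu|\to0$ in $L^1_{\rm loc}(\Omega)$.*

*Proof.* At $\zeta=0$ we have $u_0=r^{\nu+1/2}$ and $u=r^{1/2}f(-\ln r,\nu)/f(0,\nu)$. Thus $g_\nu(0)=F(\nu)/f(0,\nu)$. By (1.2), $\nu^{-1}\ln|g_\nu(0)|\to0$ along $\mathcal L$.

The map $\zeta=2\xi/(1+\xi^2)$ takes the unit disc conformally onto $\Omega$ and fixes $0$. Let $\rho<1$. For large $\nu$, the function $\nu^{-1}\ln|g_\nu(\zeta(\xi))|$ is subharmonic and non-positive near the disc $|\xi|\le\rho$. Its mean over this disc lies between its value at the center and $0$. Hence its $L^1$ norm on the disc tends to $0$. $\square$

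**Lemma 3.5.** *Let $D=\{\alpha<|\zeta|<\beta,\ \operatorname{Im}\zeta>0\}$, where $0<\alpha<\beta<\infty$. As $\ell\to\infty$ in $\mathcal L$,*
$$
\sigma_\nu(\zeta):=\nu^{-1}\ln|s_\nu(\nu\zeta)|\to2\kappa_+(\zeta)\qquad\text{in }L^1(D). \tag{3.15}
$$

*Proof.* First let $\zeta$ lie in a compact subset of the open upper half-plane, and let $\nu$ be large. Put $\psi=(I+Gq)^{-1}\varphi_\nu$, so that $T\varphi_\nu=q\psi$. The function $\psi$ is an $L^2$ solution of the radial equation with potential $q$, so $\psi=\psi(1)u$. Likewise $\varphi_\nu=\varphi_\nu(1)u_0$. From (1.7) and (3.14),
$$
b_\nu=\varphi_\nu(1)\,\psi(1)\,g_\nu .
$$
On the other hand, $\psi=\varphi_\nu-G(q\psi)$, and (1.6) gives $\psi(1)=\varphi_\nu(1)-i\chi_\nu(1)b_\nu$. Therefore
$$
b_\nu=\frac{\varphi_\nu(1)^2\,g_\nu}{1+i\varphi_\nu(1)\chi_\nu(1)\,g_\nu}. \tag{3.16}
$$
By (1.9), the denominator tends to $1$. By (1.9) and Lemma 3.4, $\nu^{-1}\ln|b_\nu|\to2\kappa$ in measure on the compact set.

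Recall that $s_\nu=1-2imb_\nu$. Where $\kappa<0$, the number $b_\nu$ is exponentially small and $s_\nu\to1$. Where $\kappa>0$, the number $b_\nu$ is exponentially large outside a set whose measure tends to zero, and $\ln|s_\nu|=\ln|b_\nu|+O(1)$. By (3.6), the set $\kappa=0$ meets each non-real ray at most once, so it has measure zero. Thus $\sigma_\nu\to2\kappa_+$ in measure on every half-annulus.

It remains to pass to $L^1$ convergence up to the real axis. Let $D_1$ be the half-annulus with radii $\alpha/2$ and $2\beta$, and let $\Phi$ map the unit disc conformally onto $D_1$. By (3.7) and (3.8), the functions $\sigma_\nu$ are subharmonic in $D_1$ and bounded above there by a constant $C$.

A sequence of subharmonic functions which is bounded above either tends to $-\infty$ locally uniformly or has a subsequence converging in $L^1_{\rm loc}$ [H, Theorem 4.1.9]. Applying this to all subsequences, we find that the functions $p_\nu=C-\sigma_\nu\circ\Phi$ converge in $L^1_{\rm loc}$ to their limit in measure.

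The $p_\nu$ are non-negative and superharmonic, so their circular means decrease with the radius. Hence, for $\frac12<\rho<1$,
$$
\int_{\rho<|\xi|<1}p_\nu\,dA\le8(1-\rho)\int_{|\xi|<1/2}p_\nu\,dA\le C'(1-\rho).
$$
The limit is bounded, so the convergence holds in $L^1$ of the whole disc. Finally, $\overline D$ avoids the corners of $D_1$. By the reflection principle, $|\Phi'|$ is bounded on $\Phi^{-1}(D)$, and (3.15) follows. $\square$

### 3.5. Proof of Theorem 2.1

Put
$$
\vartheta(t)=\frac1\pi\int_0^\pi\kappa_+(te^{i\theta})\,d\theta .
$$
By Lemma 3.5, $\nu^{-1}M_\nu(\nu t)\to\vartheta(t)$ in $L^1_{\rm loc}(0,\infty)$ along $\mathcal L$. By (3.10), the same is true of $\nu^{-1}N_\nu(\nu t)$. The latter functions are non-decreasing in $t$, and $\vartheta$ is continuous. Therefore
$$
\nu^{-1}N_\nu(\nu t)\to\vartheta(t),\qquad\ell\to\infty,\ \ell\in\mathcal L, \tag{3.17}
$$
uniformly on compact subsets of $(0,\infty)$.

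By (1.7), $N=\sum_\ell\mu_\ell N_\nu$, and every term is non-negative. Fix $\delta>0$ and keep only the terms with $\ell\in\mathcal L$ and $\delta R\le\nu\le LR$. Then (3.17) gives
$$
N(R)\ge\sum_{\ell\in\mathcal L,\ \delta R\le\nu\le LR}\mu_\ell\,\nu\,\vartheta(R/\nu)-o(R^d).
$$
Each term is $O(R^{d-1})$, and only $o(R)$ integers of this range are missing from $\mathcal L$. So the restriction $\ell\in\mathcal L$ can be dropped, and
$$
\liminf_{R\to\infty}R^{-d}N(R)\ge\frac2{(d-2)!}\int_\delta^Lt^{d-1}\vartheta(1/t)\,dt .
$$
By (2.1) and (3.7), the right side tends to $c_d/d$ as $\delta\to0$. Together with the upper bound of Section 3.3, this proves (3.13), and hence Theorem 2.1. $\square$

### 3.6. Proof of Theorem 2.2

The use of subharmonicity in the potential is due to Christiansen [C1], [C3] and was refined in [DV]. Theorem 2.1 gives no rate of convergence. We make up for this by letting $z$ range over a disc which grows with $R$.

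Let $M(R;z)$ be the function $M(R)$ for the potential $q+zp$, and put $\rho=\sqrt R$. For large $R$ and $|z|<\rho$ we have $\|q+zp\|\le R/(2c_0)$. The determinant (1.5) is then holomorphic in $z$ for $|k|=R$, so $M(R;z)$ is subharmonic in $z$. By Lemma 3.2, and by (3.9) and (3.13) for $q$, there are numbers $\varepsilon_R\to0$ such that
$$
U(z):=\varepsilon_R+c_d/d-R^{-d}M(R;z)\ge0\quad\text{for }|z|<\rho,\qquad U(0)\le2\varepsilon_R .
$$
By the Riesz theorem, $U$ is the sum of a non-negative harmonic function and a Green potential
$$
\int\ln\frac{|\rho^2-z\bar\xi|}{\rho|z-\xi|}\,d\omega(\xi),\qquad \omega\ge0 .
$$

Fix $b>0$ and $\alpha>0$, and let $R$ be so large that $\rho>2b$. Let $\omega_0$ be the restriction of $\omega$ to $|\xi|<2b$, and let $W$ be its mass. Evaluating at $z=0$, we obtain
$$
W\ln(\rho/2b)\le2\varepsilon_R. \tag{3.18}
$$
The difference between $U$ and the potential of $\omega_0$ is non-negative and harmonic in $|z|<2b$. By Harnack's inequality it is at most $6\varepsilon_R$ for $|z|\le b$.

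Let $Z_R$ be the set of $z$ with $|z|\le b$ such that $\omega_0\{|\xi-z|<t\}>W(Rt)^\alpha$ for some $t>0$. Any such $t$ is less than $1/R$. By the Vitali covering lemma, $Z_R$ is covered by discs of radii $5t_j$ with
$$
\sum_jt_j^\alpha\le R^{-\alpha}. \tag{3.19}
$$
If $|z|\le b$ and $z\notin Z_R$, then
$$
\int\ln^+\frac1{R|z-\xi|}\,d\omega_0(\xi)=\int_0^{1/R}\omega_0\{|\xi-z|<t\}\,\frac{dt}t\le\frac W\alpha .
$$
The Green function is at most $\ln(2\rho/|z-\xi|)$. For such $z$ and large $R$, (3.18) therefore gives
$$
0\le U(z)\le6\varepsilon_R+W\bigl(\ln(2\rho R)+1/\alpha\bigr)\le C\varepsilon_R. \tag{3.20}
$$

Now take $R_j=e^{\sqrt j}$. Since $\sum_j R_j^{-\alpha}<\infty$, (3.19) shows that the set of points lying in infinitely many $Z_{R_j}$ has $\alpha$-dimensional Hausdorff measure zero.

For every other $z$ with $|z|\le b$, (3.20) gives $R_j^{-d}M(R_j;z)\to c_d/d$. By (3.9), the potential $q+zp$ satisfies (3.13) along the sequence $R_j$. Since $N$ is monotone and $R_{j+1}/R_j\to1$, it satisfies (3.13) in full. As $b$ and $\alpha$ were arbitrary, Theorem 2.2 follows. $\square$

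### 3.7. Heuristic motivation of the basic result

This section is not used in the proofs. In the Born approximation, the equation $s_\nu(k)=0$ reads
$$
i\pi m\int_0^aq(r)J_\nu(kr)^2\,r\,dr=1 .
$$
For non-real $k$ of order $\nu$, the weight $|J_\nu(kr)|^2$ grows exponentially with $r$. If there is no cancellation, the integral has the size of $|J_\nu(ka)|^2$, up to a factor $e^{o(\nu)}$. Such a factor does not change the limiting distribution of the roots. In the variable $\zeta=ka/\nu$, they gather on the boundary of the region $\kappa>0$. This boundary consists of an arc joining $-1$ to $1$ and the two slits.

Cancellation can occur. By Müntz's theorem, the moments of a nonzero bounded function can vanish on any set of integers with $\sum1/\ell<\infty$. Theorem 1.2 confines exponentially strong cancellation to a set of angular momenta of density zero, which the leading term of $n_q(R)$ does not see.

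Symmetry is needed in our proof to split $s$ into the scalar factors (1.7). The following question therefore remains.

*Does $\liminf_{R\to\infty}R^{-d}n_q(R)>0$ hold for every real, bounded, compactly supported $q\neq0$, without any symmetry?*
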